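\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label={\rm(\roman*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hK}{\widehat{\mathcal{K}}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ol}{\overline}

\title[The Hodge group, the K\"ahler cone and algebraicity]{On the Hodge group, the K\"ahler cone and the algebraicity of subvarieties of compact K\"ahler manifolds}
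\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Demailly--P\u{a}un description of the K\"ahler cone from $H^{1,1}$ to the whole of $H^2$. A K\"ahler class contains a metric for which a given holomorphic $2$-form $\sigma$ has norm less than one everywhere if and only if an explicit numerical condition holds on every subvariety. The proof rests on a Calabi--Yau theorem for the equation $(\omega+\sigma-\bar\sigma)^n=\mu$. It follows that, for every compact K\"ahler manifold $X$, a real form of the Hodge group preserves a salient convex cone extending the K\"ahler cone. We deduce that the algebraicity of a subvariety $Z\subset X$ depends only on its homology class: $Z$ is Moishezon if and only if the Hodge structure $[Z]\cdot H^2(X,\bQ)$ is polarizable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

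\subsection{Reading algebraicity from cohomology}

Let $X$ be a compact K\"ahler manifold of dimension $n$, with K\"ahler cone $\cK(X)\subset H^{1,1}(X,\bR)$. By Kodaira's theorem \cite{Kod54}, the position of $\cK(X)$ relative to $H^2(X,\bQ)$ decides whether $X$ is projective. Positive rational classes of higher degree do not come from line bundles, and their effect on algebraicity is harder to see. A basic test case concerns the dual cone $\cK(X)^\vee\subset H^{n-1,n-1}(X,\bR)$.

\begin{prob}[Oguiso--Peternell \cite{OP00,OP04}]\label{prob-OP}
Suppose that $\cK(X)^\vee$ has a rational interior point. What can be said about the algebraic dimension of $X$?
\end{prob}

Surfaces with this property are projective, by Huybrechts \cite{Huy03} and Oguiso--Peternell \cite{OP00}. Lin \cite{Lin24} proved that the Albanese torus of such an $X$ is always projective and that $X$ is projective if $c_1(X)=0$. He also obtained the bound $a(X)\ge2$ for threefolds. The last two results go through classification theorems.

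The most concrete positive rational classes are those of subvarieties, and they lead to a second problem.

\begin{prob}\label{prob-sub}
Can one tell from the homology class of a subvariety $Z\subset X$ whether $Z$ is Moishezon? In particular, can a fibration of $X$ have both projective and non-projective smooth fibers?
\end{prob}

Locally over the base nothing prevents such jumps, and they occur in the twistor space of a K3 surface, which is compact but not K\"ahler.

The two problems share a difficulty. The rationality of Hodge classes is governed by the Hodge group of $H^2(X,\bQ)$. Positivity is governed by a cone in $H^{1,1}(X,\bR)$, a subspace which this group does not preserve in general. In this article we enlarge the K\"ahler cone in the directions of $H^{2,0}(X)$ and compute the enlarged cone numerically. The answer shows that a real form of the Hodge group acts on it.

\subsection{Main results}

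For a K\"ahler form $\omega$ and a $(2,0)$-form $\sigma$, let $|\sigma|_\omega$ be the pointwise operator norm, that is, the maximum of $|\sigma(u,v)|$ over unit vectors $u,v$ of type $(1,0)$. We normalize it so that $dz_1\wedge dz_2$ has norm $1$ for $\omega=i\sum dz_j\wedge d\bar z_j$. Consider the real form
$$W(X):=H^{1,1}(X,\bR)\oplus\{\sigma-\bar\sigma\mid\sigma\in H^{2,0}(X)\}$$
of $H^2(X,\bC)$. Because of the minus sign, it differs from $H^2(X,\bR)$ when $H^{2,0}(X)\neq0$. We define the \textit{extended K\"ahler cone} by
$$\hK(X):=\bigl\{[\omega+\sigma-\bar\sigma]\ \big|\ \omega\text{ K\"ahler},\ \sigma\text{ holomorphic},\ |\sigma|_\omega<1\text{ on }X\bigr\}\subset W(X).$$
It is an open convex cone containing no line. Its intersection with $H^{1,1}(X,\bR)$ and its projection to $H^{1,1}(X,\bR)$ are both equal to $\cK(X)$; see Lemma~\ref{lem-cone}. Our main theorem determines it.

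\begin{thm}\label{thm-num}
Let $X$ be a compact K\"ahler manifold. Then $\hK(X)$ is a connected component of
$$\cP(X):=\Bigl\{\xi\in W(X)\ \Big|\ \int_Z\xi^{\dim Z}>0\text{ for every subvariety }Z\subset X\text{ of positive dimension}\Bigr\}.$$
\end{thm}

When $H^{2,0}(X)=0$, this is the theorem of Demailly and P\u{a}un \cite{DP04}. In general, for $\xi=\alpha+\sigma-\bar\sigma$ and $k=\dim Z$, the integral is the real number
$$\int_Z\xi^k=\sum_{0\le 2j\le k}\frac{(-1)^j\,k!}{j!^2\,(k-2j)!}\int_Z\alpha^{k-2j}(\sigma\bar\sigma)^j .$$
Theorem~\ref{thm-num} thus says exactly how small a holomorphic $2$-form can be made by varying the metric within a K\"ahler class.

\begin{cor}\label{cor-norm}
Let $\alpha$ be a K\"ahler class and $\sigma\ne0$ a holomorphic $2$-form on $X$. There is a smallest $t>0$ such that $\int_Z(\alpha+t\sigma-t\bar\sigma)^{\dim Z}=0$ for some subvariety $Z\subset X$, and
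$$\inf_{\omega\in\alpha\text{ K\"ahler}}\ \max_X|\sigma|_\omega=\frac1t .$$
\end{cor}

The analytic input is the following extension of Yau's theorem \cite{Yau78}.

\begin{thm}\label{thm-MA}
Let $\omega$ be a K\"ahler form and $\sigma$ a holomorphic $2$-form on $X$ with $|\sigma|_\omega<1$. Let $\mu$ be a smooth positive volume form with $\int_X\mu=\int_X(\omega+\sigma-\bar\sigma)^n$. Then there is a unique K\"ahler form $\omega'\in[\omega]$ such that
$$|\sigma|_{\omega'}<1\quad\text{and}\quad(\omega'+\sigma-\bar\sigma)^n=\mu .$$
\end{thm}

Let $G$ be the Hodge group of $H^2(X,\bQ)$. The elements of $G(\bC)$ which preserve $W(X)$ make up a real form of $G(\bC)$. We call its identity component the \textit{twisted Hodge group} and denote it by $G^\dagger$. The polynomials defining $\cP(X)$ are $G$-invariant, so Theorem~\ref{thm-num} has the following consequence.

\begin{thm}\label{thm-Hdg}
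For every compact K\"ahler manifold $X$, the group $G^\dagger$ preserves $\hK(X)$. In particular, if $\alpha$ is a K\"ahler class and $g\in G^\dagger$, then the $(1,1)$-part of $g\alpha$ is a K\"ahler class.
\end{thm}

For a very general torus, $G^\dagger$ is the image of $\mathrm{SL}_n(\bH)$ acting on the positive definite quaternionic Hermitian matrices. For a very general K3 surface, it is $\mathrm{SO}^0(1,21)$ acting on the Lorentz cone. Theorem~\ref{thm-Hdg} provides a symmetry of this kind on an arbitrary compact K\"ahler manifold. We use it to answer Problem~\ref{prob-sub}. An effective cycle is called Moishezon if all its components are.

\begin{thm}\label{thm-cycles}
Let $Z$ be an effective cycle of dimension $k\ge1$ on a compact K\"ahler manifold $X$, and let $\alpha\in\cK(X)$. The following are equivalent:
\begin{enumerate}
\item $Z$ is Moishezon.
\item The Hodge structure $[Z]\cdot H^2(X,\bQ)\subset H^{2n-2k+2}(X,\bQ)$ is polarizable.
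\item The function $g\mapsto\int_Z\alpha^{k-1}\cdot g\alpha$ is bounded on $G^\dagger$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-hom}
Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}
\item Let $f\colon Y\to X$ be a holomorphic map from a finite disjoint union of projective manifolds. Every effective cycle whose class lies in $f_*H_\bullet(Y,\bQ)$ is Moishezon. In particular, a subvariety whose class is a rational linear combination of classes of Moishezon subvarieties is Moishezon.
\item If one fiber of a flat surjective morphism $X\to B$ is Moishezon, then so are all the fibers. The given fiber may be singular or reducible.
\end{enumerate}
\end{cor}

The case $Z=X$ of Theorem~\ref{thm-cycles} also covers Problem~\ref{prob-OP}.

\begin{cor}\label{cor-OP}
A compact K\"ahler manifold $X$ is projective if and only if $G^\dagger$ is compact. This is the case when $\cK(X)^\vee$ has a rational interior point.
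\end{cor}

\begin{rem}
The algebraic dimension of a subvariety is not a homological invariant. Let $T$ be a torus of positive dimension without divisors, and let $\mathcal L$ be the Poincar\'e bundle on $T\times\hat T$. The fibers $\bP(\cO_T\oplus L)$ of $\bP(\cO\oplus\mathcal L)\to\hat T$ have algebraic dimension $1$ when $L$ is torsion, and $0$ otherwise. Corollary~\ref{cor-hom} says that such a jump never reaches the maximal value.
\end{rem}

\subsection{Outline of the proofs and earlier work}

The condition $|\sigma|_\omega<1$ is the positivity of a Hermitian matrix of size $2n$ which depends linearly on $(\omega,\sigma)$, and $(\omega+\sigma-\bar\sigma)^n$ is proportional to the square root of its determinant. This is the algebra of the Moore determinant. It also underlies the quaternionic Monge--Amp\`ere equation of Alesker and Verbitsky \cite{AV10}, but here $X$ carries no hypercomplex structure and $\sigma$ may degenerate arbitrarily. We prove Theorem~\ref{thm-MA} by Yau's continuity method. The main point is that the holomorphicity of $\sigma$ makes the third-order terms in the Aubin--Yau estimate balance exactly; see Lemma~\ref{lem-third}.

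For Theorem~\ref{thm-num}, we follow the plan of \cite{DP04}: first construct a strictly positive current, then remove its singularities by induction on the dimension of subvarieties. The current comes from the duality argument of Lamari \cite{Lam99} and Chiose \cite{Chi16}; see also \cite{Pop16}, and \cite{Tos26} for its recent use in the transcendental Morse inequality. The smoothing is adapted from B{\l}ocki--Ko{\l}odziej \cite{BK07} and G.~Chen \cite{Che21}. Numerical criteria for other equations, including the $J$-equation and equations whose coefficients are positive closed forms, were obtained in \cite{Che21,DaP21,Son20,FM24}.

The real form of the Hodge group defined by the Weil operator is classical. Deligne \cite[\S2]{Del72} used its compactness to express polarizability. Once $G^\dagger$ is known to preserve a convex cone, a bounded orbit has a fixed barycenter, and this fixed point yields a big line bundle. This proves Theorem~\ref{thm-cycles}. No classification theorem or result of the minimal model program is used.

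\subsection{Organization of the article}

Section~\ref{sec-prelim} contains the linear algebra and the facts about Hodge groups that we need. Theorem~\ref{thm-MA} is proved in Section~\ref{sec-MA}. Positive currents are constructed and smoothed in Section~\ref{sec-currents}, and Theorem~\ref{thm-num} follows in Section~\ref{sec-num}. The applications to algebraicity are in Section~\ref{sec-alg}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Convention and terminology}

Manifolds are connected unless stated otherwise. Subvarieties are closed, reduced and irreducible, and may be equal to the ambient manifold. Analytic subsets are closed, and may be reducible or empty. Resolutions of subvarieties of a compact K\"ahler manifold are chosen to be K\"ahler. The $(1,1)$-part of a class $\xi$ is written $\xi^{1,1}$. For a matrix $A$, we write $A^*=\bar A^{t}$. Constants denoted by $C$ may change from line to line.

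\subsection{Twisted forms}

Let $E$ be a complex vector space of dimension $n$. A \textit{twisted form} on $E$ is a $2$-form $x=\omega+\sigma-\bar\sigma$, with $\omega$ real of type $(1,1)$ and $\sigma$ of type $(2,0)$. In coordinates,
$$\omega=i\sum_{j,k}a_{jk}\,dz_j\wedge d\bar z_k,\qquad\sigma=\sum_{j<k}s_{jk}\,dz_j\wedge dz_k,$$
where $a$ is Hermitian and $s$ is skew-symmetric. We attach to $x$ the real quadratic form
$$q_x(u,v):=\sum a_{jk}u_j\bar u_k+\sum a_{jk}v_j\bar v_k+2\operatorname{Re}\sigma(u,v)$$
on $E\oplus E$. It does not depend on the coordinates, and it is the Hermitian form in the variables $(u,\bar v)$ with matrix
$$M(x):=\begin{pmatrix}a&s\\ s^*&\bar a\end{pmatrix}.$$
We say that $x$ is \textit{positive}, and write $x>0$, if $q_x$ is positive definite. This means precisely that $\omega>0$ and $|\sigma|_\omega<1$. We write $x\ge y$ if $q_{x-y}$ is positive semi-definite. For real $(1,1)$-forms these notions are the usual ones. The relation $x\ge y$ is preserved by pullback, and positivity is preserved by restriction to subspaces.

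With $J=\bigl(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\bigr)$, we have $J\ol{M(x)}J^{-1}=M(x)$. If $x>0$, then the same identity holds for $M(x)^{-1}$. Hence the diagonal blocks of $M(x)^{-1}$ are of the form $B$ and $\bar B$, with $B$ positive definite.

Define a polynomial $P$ by $x^n=n!\,P(x)\prod_j(i\,dz_j\wedge d\bar z_j)$.

\begin{lem}\label{lem-alg}
We have $P(x)^2=\det M(x)$ for every twisted form $x$. If $x>0$, then $P(x)>0$, and the following hold for all twisted forms $x'$ and $y$:
\begin{enumerate}
\item $n\,y\wedge x^{n-1}=\frac12\tr\bigl(M(x)^{-1}M(y)\bigr)\,x^n$.
\item If $y\ge0$, then $y\le 2n\,\dfrac{y\wedge x^{n-1}}{x^n}\,x$.
\item If $y\ge0$ and $x'\ge x$, then $y\wedge x'^{\,n-1}\ge y\wedge x^{n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
A linear change of coordinates $T$ multiplies both $P^2$ and $\det M$ by $|\det T|^4$. If $\omega>0$, we can choose coordinates in which $a=I$ and $\sigma=\sum_l\lambda_l\,dz_{2l-1}\wedge dz_{2l}$ with $\lambda_l\ge0$. Then
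$$P(x)=\prod_l(1-\lambda_l^2),\qquad\det M(x)=\prod_l(1-\lambda_l^2)^2 .$$
So the polynomial identity $P^2=\det M$ holds on an open set, hence everywhere. If $x>0$, then all $\lambda_l<1$ and $P(x)>0$.

Differentiating $\log P=\frac12\log\det M$ gives (i). If $y\geq0$, the largest eigenvalue of $M(x)^{-1}M(y)$ is at most its trace, which gives (ii).

For (iii), let $\mu_1,\dots,\mu_{2n}\ge1$ be the eigenvalues of $M(x')$ relative to $M(x)$. They are the roots of $t\mapsto P(x'-tx)^2$, so each occurs with even multiplicity. Therefore
$$P(x')/P(x)=(\mu_1\cdots\mu_{2n})^{1/2}\ge\mu_p\quad\text{for all }p .$$
This means that $P(x')M(x')^{-1}\ge P(x)M(x)^{-1}$, and (iii) follows from (i).
\end{proof}

On a manifold, twisted forms and their positivity are defined pointwise. For a twisted form $T$ with distribution coefficients, $T\ge0$ means that in each chart $q_T(u,v)$ is a positive measure for all constant vectors $u,v$.

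\subsection{The extended K\"ahler cone}

Let $(X,\omega_0)$ be a compact K\"ahler manifold of dimension $n$. By a \textit{closed twisted form} we mean a smooth form $\omega+\sigma-\bar\sigma$ with $d\omega=0$ and $\sigma$ holomorphic, hence closed. Every class in $W(X)$ is represented by such a form. By the $\partial\bar\partial$-lemma, two representatives differ by $\ddb\varphi$ for a smooth real function $\varphi$. The cone $\hK(X)$ is the set of classes of positive closed twisted forms. We call the elements of its closure \textit{nef}.

\begin{lem}\label{lem-cone}
\leavevmode
\begin{enumerate}
\item $\hK(X)$ is an open convex cone contained in $\cP(X)$. It contains $\cK(X)$ and is mapped onto $\cK(X)$ by $\xi\mapsto\xi^{1,1}$.
\item Given a norm on $W(X)$, there is a $C$ such that $\|\xi\|\le C\int_X\xi^{1,1}\cdot[\omega_0]^{n-1}$ for all nef $\xi$.
\item Pullbacks by holomorphic maps between compact K\"ahler manifolds preserve nef classes.
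\end{enumerate}
\end{lem}

\begin{proof}
Positivity is an open convex condition, and it implies the positivity of the $(1,1)$-part. By Lemma~\ref{lem-alg}, the $k$-th power of a positive twisted form restricts to a positive volume form on every complex submanifold of dimension $k$. This proves (i). The entries of a positive definite matrix are bounded by its trace, so the $L^1$ norm of a positive twisted form $x$ is at most $C\int_Xx\wedge\omega_0^{n-1}$. This gives (ii). Finally, if $f\colon Y\to X$ is holomorphic, $x>0$ and $\omega_Y$ is a K\"ahler form on $Y$, then $f^*x+\varepsilon\omega_Y>0$ for all $\varepsilon>0$, which gives (iii).
\end{proof}

In particular, a class in $H^{1,1}(X,\bR)$ is nef in our sense if and only if it is nef in the usual one.

\subsection{The twisted Hodge group}\label{ssec-Hdg}

For $z\in\bC$ with $|z|=1$, let $h(z)$ be the real automorphism of $H^2(X,\bC)$ which acts on $H^{p,q}(X)$ by $z^{p-q}$. The \textit{Hodge group} $G$ is the smallest algebraic subgroup of $\mathrm{GL}(H^2(X,\bQ))$ defined over $\bQ$ whose real points contain all the $h(z)$. By minimality, $G$ is connected, it preserves every rational sub-Hodge structure, and it fixes every rational tensor fixed by $h$. Hence $G$ acts on each quotient Hodge structure $V$ of $H^2(X,\bQ)$. The subspace $V^G$ consists of rational classes of type $(1,1)$, and $V^G\otimes\bC$ is the fixed subspace of $G(\bC)$ in $V_\bC$.

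The space $W(X)$ is the fixed locus of the antilinear involution $\tau(\xi):=h(i)\bar\xi$. Since $h(i)\in G(\bR)$, the map $g\mapsto\tau g\tau=h(i)\,\bar g\,h(i)$ is an antiholomorphic involution of $G(\bC)$. Its fixed subgroup is the stabilizer of $W(X)$, whose identity component is $G^\dagger$. The Lie algebra of $G^\dagger$ is thus a real form of that of $G(\bC)$. Consequently $G^\dagger$ is Zariski dense in $G(\bC)$.

\begin{lem}\label{lem-pol}
If a quotient Hodge structure $V$ of $H^2(X,\bQ)$ is polarizable, then $G^\dagger$ preserves a definite Hermitian form on $V_\bC$.
\end{lem}

\begin{proof}
A polarization $Q$ of $V$ is rational and $h$-invariant, so it is $G$-invariant. The Hermitian form $Q(u,\tau v)$ is definite, and $G^\dagger$ commutes with $\tau$.
\end{proof}

\section{A Monge--Amp\`ere equation with a holomorphic 2-form}\label{sec-MA}

In this section we prove Theorem~\ref{thm-MA}. Set $x:=\omega+\sigma-\bar\sigma$ and $x_\varphi:=x+\ddb\varphi$. We first establish a priori estimates for smooth solutions of
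\begin{equation}\label{eq-MA}
x_\varphi^n=e^Fx^n,\qquad x_\varphi>0,\qquad\max_X\varphi=-1 .
\end{equation}
The constants depend only on $X$, $x$ and a bound for $\|F\|_{C^2}$. Fix $c>0$ such that $x\ge c\,\omega$.

\subsection{The uniform estimate}

\begin{lem}\label{lem-C0}
We have $|\varphi|\le C$.
\end{lem}

\begin{proof}
Let $\Theta$ be the $(n-1,n-1)$-part of $n\int_0^1x_{t\varphi}^{n-1}\,dt$. It is a polynomial in the closed forms $\omega$, $\ddb\varphi$, $\sigma$, $\bar\sigma$, so it is closed. It satisfies $x_\varphi^n-x^n=\ddb\varphi\wedge\Theta$. Since $x_{t\varphi}\ge(1-t)c\,\omega$, Lemma~\ref{lem-alg}(iii) shows that $y\wedge\Theta\ge c^{n-1}y\wedge\omega^{n-1}$ for every $(1,1)$-form $y\ge0$. Put $v:=-\varphi\ge1$. For $p\ge1$, Stokes' formula gives
$$C\int_Xv^p\omega^n\ge\int_Xv^p(x_\varphi^n-x^n)=p\int_Xv^{p-1}\,i\partial v\wedge\bar\partial v\wedge\Theta\ge p\,c^{n-1}\int_Xv^{p-1}\,i\partial v\wedge\bar\partial v\wedge\omega^{n-1}.$$
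Thus $\|\nabla v^{(p+1)/2}\|_{L^2}^2\le Cp\int_Xv^{p+1}\omega^n$. The Sobolev inequality and Moser iteration give $\max v\le C\|v\|_{L^2}$, and hence $\max v\le C\|v\|_{L^1}$. As $\omega+\ddb\varphi>0$ and $\max\varphi=-1$, Green's formula bounds $\|v\|_{L^1}$.
\end{proof}

\subsection{The second-order estimate}

Fix a point of $X$, and take holomorphic normal coordinates for $\omega$ centered there. Let $a$ and $s$ be the coefficient matrices of $\omega+\ddb\varphi$ and $\sigma$. Write $M:=M(x_\varphi)$, and let $B$ be the upper left block of $M^{-1}$. By Lemma~\ref{lem-alg}(i), the linearization of $\varphi\mapsto\log(x_\varphi^n/x^n)$ is the elliptic operator
$$Lu:=\frac{n\,\ddb u\wedge x_\varphi^{n-1}}{x_\varphi^n}=\tfrac12\tr\bigl(M^{-1}M(\ddb u)\bigr)=\tr\bigl(B\cdot(\partial_j\bar\partial_ku)\bigr).$$
Let $w:=\tr_\omega(\omega+\ddb\varphi)>0$, let $\nabla w$ be the column vector $(\partial_jw)_j$, and set $N:=(\nabla w)^*B\,\nabla w$. At the center of the chart, $\tr M=2w$ and $\tr M^{-1}=2\tr B$.

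\begin{lem}\label{lem-third}
At the center of the chart,
$$\sum_{p=1}^n\tr\bigl(M^{-1}\,\partial_pM\;M^{-1}\,\bar\partial_pM\bigr)\ge\frac{2N}{w}.$$
\end{lem}

\begin{proof}
On $n$-tuples of square matrices of size $2n$, consider the Hermitian inner product
$$\langle A,A'\rangle:=\sum_p\tr\bigl(M^{-1}A_pM^{-1}A_p'^{\,*}\bigr).$$
The sum in the statement is $\|D\|^2$, where $D_p:=\partial_pM$. We may assume that $N>0$. Since $s^*$ is antiholomorphic and $\bar a=a^t$, we have
$$D_p=\begin{pmatrix}\partial_pa&\partial_ps\\0&\partial_pa^t\end{pmatrix}.$$
Since $\omega+\ddb\varphi$ is closed, $\sum_p\partial_pa_{jp}=\sum_p\partial_ja_{pp}=\partial_jw$. Let $e_1,\dots,e_{2n}$ be the standard basis of $\bC^{2n}$, and define the column vectors $\zeta:=(\nabla w,0)$ and $\eta:=(0,\ol{\nabla w})$. The vanishing of the lower left block of $D_p$ gives
$$\sum_pD_pe_p=\zeta,\qquad\sum_pe_{n+p}^*D_p=\eta^* .$$
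Moreover $\zeta^*M^{-1}\zeta=\eta^*M^{-1}\eta=N$, because the diagonal blocks of $M^{-1}$ are $B$ and $\bar B$.

Define tuples $R$ and $S$ by $R_p:=\zeta\,e_p^*M$ and $S_p:=Me_{n+p}\,\eta^*$. For every tuple $A$,
$$\langle A,R\rangle=\zeta^*M^{-1}\sum_pA_pe_p,\qquad\langle A,S\rangle=\sum_pe_{n+p}^*A_pM^{-1}\eta .$$
Hence $\langle D,R\rangle=\langle D,S\rangle=N$ and $\|R\|^2=\|S\|^2=Nw$. Also $\langle R,S\rangle=0$, since $e_{n+p}^*\zeta=0$. Bessel's inequality gives $\|D\|^2\ge2N^2/(Nw)$.
\end{proof}

\begin{lem}\label{lem-C2}
We have $C^{-1}\omega\le x_\varphi\le C\omega$.
\end{lem}

\begin{proof}
We compute at the center of a normal chart. By \eqref{eq-MA}, $\log\det M=2F+\log\det M(x)$. Apply $\sum_p\partial_p\bar\partial_p$ to this identity. As $s$ is holomorphic, the off-diagonal blocks of $\partial_p\bar\partial_pM$ vanish, and Lemma~\ref{lem-third} gives
$$\sum_p\tr(B\,\partial_p\bar\partial_pa)\ge\frac Nw-C .$$
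As $\omega+\ddb\varphi$ is closed and positive, we have $\partial_j\bar\partial_kw=\sum_p\partial_p\bar\partial_pa_{jk}+O(w)$, where the error comes from the curvature of $\omega$. Thus $Lw\ge N/w-C-Cw\tr B$. Since $4w\tr B=\tr M\cdot\tr M^{-1}\ge1$, we obtain
$$L\log w=\frac{Lw}{w}-\frac N{w^2}\ge-C_1\tr B$$
for some constant $C_1$. On the other hand,
$$L\varphi=n-\tfrac12\tr\bigl(M^{-1}M(x)\bigr)\le n-c\tr B .$$
With $A:=(C_1+1)/c$, it follows that $L(\log w-A\varphi)\ge\tr B-An$.

At a maximum point of $\log w-A\varphi$ we therefore have $\tr M^{-1}\le2An$. As $\det M$ is bounded above, $w\le C$ at that point. By Lemma~\ref{lem-C0}, $w\le C$ on $X$. So the eigenvalues of $M$ in $\omega$-unitary frames are bounded above. They are bounded away from zero because $\det M$ is.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-MA}}

We first bound the higher derivatives of a solution of \eqref{eq-MA}. Work in a fixed relatively compact chart. For a positive definite $M$, the minimum of $\tr(HM)$ over positive definite Hermitian $H$ with $\det H=1$ is $2n(\det M)^{1/2n}$, and it is attained at a multiple of $M^{-1}$. By Lemma~\ref{lem-C2}, there is a fixed compact set $\cN$ of such matrices $H$ for which
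$$\min_{H\in\cN}\Bigl(\tr\bigl(HM(\ddb\varphi)\bigr)+\tr\bigl(HM(x)\bigr)\Bigr)=2n\bigl(e^FP(x)\bigr)^{1/n}.$$
This is a concave, uniformly elliptic Bellman equation for the real Hessian of $\varphi$. Its leading coefficients are constant and its other terms are uniformly Lipschitz. The Evans--Krylov--Caffarelli estimate \cite[Theorems~6.6 and~8.1]{CC95} and Lemma~\ref{lem-C0} bound $\varphi$ in $C^{2,\lambda}$ for some $\lambda\in(0,1)$. Schauder estimates for the derivatives of \eqref{eq-MA} then bound every $C^k$ norm of $\varphi$ in terms of the $C^l$ norms of $F$.

Now write $\mu=e^{F_1}x^n$. For $t\in[0,1]$, consider \eqref{eq-MA} with $F=tF_1+c_t$, where the constant $c_t$ is chosen so that $\int_Xe^Fx^n=\int_Xx^n$. The set of $t$ for which there is a smooth solution contains $0$, and it is closed by the above estimates. At a solution, $L$ is a scalar elliptic operator of index zero whose kernel consists of the constants. By Stokes' formula its image lies in the space of functions of mean zero for $x_\varphi^n$, so it is equal to that space. The implicit function theorem in H\"older spaces and elliptic regularity show that the set of such $t$ is open. Hence there is a solution for $t=1$, and we take $\omega'=\omega+\ddb\varphi$.

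If $\varphi$ and $\varphi'$ are two solutions, then
$$\ddb(\varphi'-\varphi)\wedge\int_0^1x_{(1-t)\varphi+t\varphi'}^{n-1}\,dt=0 .$$
This equation for $\varphi'-\varphi$ is elliptic by Lemma~\ref{lem-alg}(i), so $\varphi'-\varphi$ is constant by the maximum principle.\qed

\section{Positive twisted currents}\label{sec-currents}

In this section, $(X,\omega_0)$ is a compact K\"ahler manifold of dimension $n\ge1$, and $x$ is a closed twisted form on $X$.

\subsection{Nef classes of positive volume}

\begin{pro}\label{pro-current}
If $[x]$ is nef and $\int_Xx^n>0$, then there exist $\delta>0$ and a quasi-plurisubharmonic function $\varphi$ such that $x+\ddb\varphi\ge\delta\omega_0$.
\end{pro}

\begin{proof}
For $0<\varepsilon\le1$, the class $[x+\varepsilon\omega_0]$ lies in $\hK(X)$. Put $V_\varepsilon:=\int_X(x+\varepsilon\omega_0)^n$. Choose $K>0$ such that $\int_X\omega_0\wedge(x+\varepsilon\omega_0)^{n-1}\le K$ for all these $\varepsilon$, and set $\delta:=\frac1{2nK}\int_Xx^n$.

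Let $\mathcal F$ be the space of smooth $\bR$-linear bundle maps $\Psi$ from twisted forms to real $2n$-forms. We write $\Psi\ge0$ if $\Psi(y)\ge0$ whenever $y\ge0$. Let $\mathcal F_0\subset\mathcal F$ be the subspace defined by $\int_X\Psi(\ddb u)=0$ for all smooth real functions $u$. It contains $\Psi_0\colon y\mapsto y\wedge\omega_0^{n-1}$. Since $\Psi_0(y)>0$ for every non-zero $y\ge0$, each element of $\mathcal F$ is dominated by a multiple of $\Psi_0$.

\begin{claim}
If $\Psi\in\mathcal F_0$ and $\Psi\ge0$, then $\int_X\Psi(x-\delta\omega_0)\ge0$.
\end{claim}

To prove the claim, we may add a small multiple of $\Psi_0$ and rescale, so that $\mu:=\Psi(\omega_0)$ is a positive volume form of mass $1$. By Theorem~\ref{thm-MA}, there is a positive twisted form $x_\varepsilon=x+\varepsilon\omega_0+\ddb\varphi_\varepsilon$ with $x_\varepsilon^n=V_\varepsilon\mu$. Define a positive function $f$ by $\omega_0\wedge x_\varepsilon^{n-1}=fx_\varepsilon^n$. Then $\int_Xf\mu\le K/V_\varepsilon$, and $x_\varepsilon\ge\omega_0/(2nf)$ by Lemma~\ref{lem-alg}(ii). The Cauchy--Schwarz inequality gives
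$$\int_X\Psi(x)+\varepsilon=\int_X\Psi(x_\varepsilon)\ge\frac1{2n}\int_X\frac\mu f\ge\frac{V_\varepsilon}{2nK}.$$
The claim follows by letting $\varepsilon\to0$.

By the M.~Riesz extension theorem, the functional $\Psi\mapsto\int_X\Psi(x-\delta\omega_0)$ on $\mathcal F_0$ extends to a linear functional $T$ on $\mathcal F$ which is non-negative on all $\Psi\ge0$. Such a functional is continuous for the uniform norm. So $T$ is a twisted form with measure coefficients, and $T\ge0$.

The difference $S:=T-(x-\delta\omega_0)$ annihilates $\mathcal F_0$. This space contains every $\Psi$ which vanishes on $(1,1)$-forms, so $S$ is a real $(1,1)$-current. It also contains $y\mapsto y\wedge\Omega$ for every real $\partial\bar\partial$-closed $(n-1,n-1)$-form $\Omega$. Taking for $\Omega$ the $(n-1,n-1)$-parts of exact forms shows that $S$ is closed, and taking harmonic forms shows that its class is zero. By the $\partial\bar\partial$-lemma, $S=\ddb\varphi$ for a real distribution $\varphi$. Thus $x+\ddb\varphi\ge\delta\omega_0$. The $(1,1)$-part of this inequality shows that $\varphi$ is quasi-plurisubharmonic.
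\end{proof}

\subsection{Smoothing}

The next statement shows that the obstruction to smoothing is concentrated along an analytic subset.

\begin{pro}\label{pro-glue}
Let $\varphi$ be a quasi-plurisubharmonic function such that $x+\ddb\varphi\ge\delta\omega_0$, where $\delta>0$. There is an analytic subset $E\subsetneq X$ with the following property. Let $\gamma\le\frac\delta2\omega_0$ be a smooth real $(1,1)$-form on $X$. If $x+\ddb\psi\ge\gamma$ on a neighborhood of $E$ for some smooth function $\psi$ defined there, then $x+\ddb\Phi\ge\gamma$ on $X$ for some smooth function $\Phi$ on $X$.
\end{pro}

\begin{proof}
We may assume that $\varphi\le0$. Let $m(z,r)$ be the supremum of $\varphi$ on the geodesic ball of center $z$ and radius $r$. The Lelong number of $\varphi$ at $z$ is $\nu(z)=\lim_{r\to0}m(z,r)/\log r$.

Choose open sets $U_j'\Subset U_j$, for $1\le j\le l$, such that the $U_j'$ cover $X$ and each $U_j$ is relatively compact in a coordinate chart. Fix a smooth radial probability density $\chi$ on $\bC^n$ supported in $\{\frac12\le|z|\le1\}$, and let $\chi_r$ be its rescaling to radius $r$. For small $r$, the convolution $\varphi_{j,r}:=\varphi*\chi_r$, computed in the $j$-th chart, is a smooth function near $\ol{U_j}$.

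\begin{claim}
There is a $C_0>0$ such that the following hold for all small $r$:
\begin{enumerate}
\item $x+\ddb\varphi_{j,r}\ge\frac{3\delta}4\omega_0$ on $\ol{U_j}$.
\item $|\varphi_{j,r}(z)-m(z,r)|\le C_0\bigl(|m(z,r)|+1\bigr)/|\log r|$ for $z\in\ol{U_j}$.
\end{enumerate}
Moreover:
\begin{enumerate}[start=3]
\item If $\nu<c$ on a compact set $K$, then $m(z,r)\ge c\log r$ on $K$ for all small $r$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the claim]
Convolution gives $x*\chi_r+\ddb\varphi_{j,r}\ge\delta\,\omega_0*\chi_r$. Since $x*\chi_r\to x$ and $\omega_0*\chi_r\to\omega_0$ uniformly, (i) follows.

Choose $R>0$ and a smooth function $\rho$ such that $v:=\varphi+\rho$ is plurisubharmonic and non-positive on the $2R$-neighborhood of $\ol{U_j}$ in the chart. For $z\in\ol{U_j}$ and $r\le R$, let $m_j(z,r)$ be the supremum of $v$ on the Euclidean ball of center $z$ and radius $r$. It is a convex, non-decreasing, non-positive function of $\log r$. Hence for $A>1$ and $Ar\le R$,
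\begin{equation}\label{eq-conv}
0\le m_j(z,r)-m_j(z,r/A)\le m_j(z,Ar)-m_j(z,r)\le\log A\cdot\frac{|m_j(z,r)|}{\log(R/r)} .
\end{equation}
Compare the non-positive subharmonic function $v-m_j(z,t)$ with its Poisson integral on the ball of center $z$ and radius $t$. This shows that the mean of $v$ on the boundary sphere lies between
$$m_j(z,t)-C\bigl(m_j(z,t)-m_j(z,t/2)\bigr)\quad\text{and}\quad m_j(z,t).$$
We use this for $r/2\le t\le r$. Also, the geodesic ball of radius $r$ lies between the Euclidean balls of radii $r/A$ and $Ar$ for a fixed $A$, and $\rho$ varies by $O(r)$ on these balls. By \eqref{eq-conv}, both $\varphi_{j,r}(z)$ and $m(z,r)$ therefore differ from $m_j(z,r)-\rho(z)$ by at most
$$C\,\frac{|m_j(z,r)|}{|\log r|}+Cr .$$
In particular $|m_j(z,r)|\le2|m(z,r)|+C$ for small $r$, and (ii) follows.

For (iii), let $z_0\in K\cap U_j$. Choose $c'<c$ and a small $r_0$ with $|m_j(z_0,r_0)|<c'\log(R/2r_0)$. For $|z-z_0|\le r_0$ we have $m_j(z,2r_0)\ge m_j(z_0,r_0)$. By convexity, the slope of $m_j(z,\cdot)$ with respect to $\log r$ is then at most $c'$ for $r\le2r_0$. So $m(z,r)\ge c'\log r-C$ for $z$ near $z_0$ and small $r$. We conclude by the compactness of $K$.
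\end{proof}

Choose smooth functions $f_j\colon X\to[-1,0]$ with $f_j=0$ on $U_j'$ and $f_j=-1$ on $\partial U_j$. Choose $\eta>0$ such that $\eta\,\ddb f_j\ge-\frac\delta4\omega_0$ for all $j$, and set
$$c:=\frac\eta{16C_0},\qquad E:=\{\nu\ge c\}.$$
By Siu's theorem \cite{Siu74}, $E$ is a proper analytic subset of $X$.

Let $\gamma$ and $\psi$ be as in the statement. Choose an open set $U_0\supset E$ whose closure lies in the given neighborhood of $E$. For small $r$, define
$$u_0:=\psi+2c\log r\ \text{ on }\ol{U_0},\qquad u_j:=\varphi_{j,r}+\eta f_j\ \text{ on }\ol{U_j}\quad(1\le j\le l).$$
By (i), all these functions satisfy $x+\ddb u_j\ge\gamma$. By (iii), we have $m(z,r)\ge c\log r$ outside $U_0$. By (ii),
\begin{equation}\label{eq-close}
|\varphi_{j,r}(z)-m(z,r)|\le\eta/4\qquad\text{if }z\in\ol{U_j}\text{ and }m(z,r)\ge3c\log r .
\end{equation}

We check that, when $r$ is small, for every $j\ge0$ and $z\in\partial U_j$ there is a $k\ge0$ with $z\in U_k$ and $u_k(z)\ge u_j(z)+\eta/2$.
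\begin{itemize}
\item Suppose that $j=0$. Take $k\ge1$ with $z\in U_k'$. Then $u_k(z)\ge c\log r-\eta/4$ by \eqref{eq-close}, while $u_0(z)\le2c\log r+C$.
\item Suppose that $j\ge1$ and $m(z,r)\ge3c\log r$. Take $k\ge1$ with $z\in U_k'$. Then \eqref{eq-close} gives $u_k(z)-u_j(z)\ge\eta-\eta/2$.
\item Suppose that $j\ge1$ and $m(z,r)<3c\log r$. Then $z\in U_0$, and we take $k=0$. Indeed, (ii) gives $u_j(z)\le\frac56m(z,r)\le\frac52c\log r$, while $u_0(z)\ge2c\log r-C$.
\end{itemize}

Fix such an $r$. Let $\Phi(z)$ be the regularized maximum of the numbers $u_j(z)$ with $z\in U_j$, taken with parameter less than $\eta/4$; see \cite[Chapter~I, 5.18 and 5.19]{Dem}. By what we have just checked, $\Phi$ is smooth on $X$. The regularized maximum is convex, non-decreasing in each variable, and commutes with the addition of constants. So at each point $\ddb\Phi$ dominates a convex combination of the $\ddb u_j$, and $x+\ddb\Phi\ge\gamma$.
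\end{proof}

\section{Proofs of Theorem~\ref{thm-num} and Corollary~\ref{cor-norm}}\label{sec-num}

\begin{pro}\label{pro-ind}
Let $(X,\omega_0)$ be a compact K\"ahler manifold, and let $x$ be a closed twisted form whose class is nef and belongs to $\cP(X)$. For every analytic subset $A\subset X$, there is a smooth function $\psi$ on $X$ such that $x+\ddb\psi>0$ on a neighborhood of $A$.
\end{pro}

\begin{proof}
We argue by induction on $k:=\dim A$. If $A$ is finite, we take $\psi=C|z|^2$ in coordinates centered at each of its points, with $C$ large.

Assume that $k\ge1$. Let $\pi\colon Y\to X$ be the disjoint union of resolutions of the $k$-dimensional components of $A$, and let $\omega_Y$ be a K\"ahler form on $Y$. On each component of $Y$, the class $\pi^*[x]$ is nef by Lemma~\ref{lem-cone}(iii), and its top power is positive because $[x]\in\cP(X)$. Apply Propositions~\ref{pro-current} and~\ref{pro-glue} on each component, with a common $\delta>0$, and let $E\subset Y$ be the union of the resulting analytic subsets. Choose an analytic subset $A'\subset A$ of dimension less than $k$ which contains $\pi(E)$ and such that $\pi$ maps $Y\setminus\pi^{-1}(A')$ isomorphically onto $A\setminus A'$.

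By induction, there are a smooth function $\psi'$ on $X$, a neighborhood $O$ of $A'$ and an $\varepsilon>0$ such that $x+\ddb\psi'\ge\varepsilon\omega_0$ on $\ol O$. Decreasing $\varepsilon$, we may assume that $\varepsilon\pi^*\omega_0\le\frac\delta2\omega_Y$. Proposition~\ref{pro-glue} with $\gamma=\varepsilon\pi^*\omega_0$ gives a smooth function $\Phi$ on $Y$ such that
$$\pi^*x+\ddb\Phi\ge\varepsilon\pi^*\omega_0 .$$
By \cite[Lemma~2.1]{DP04}, there is a function $\rho$ which is smooth on $X\setminus A'$, tends to $-\infty$ along $A'$, and satisfies $\ddb\rho\ge-\frac\varepsilon2\omega_0$. We regard $\Phi+\rho$ as a function on the manifold $A\setminus A'$, where it satisfies $x+\ddb(\Phi+\rho)>0$.

Subtract a constant from $\psi'$ so that $\psi'<\Phi+\rho-1$ on $A\cap\partial O$. Define $\theta$ on $A\setminus A'$ to be a regularized maximum of $\Phi+\rho$ and $\psi'$ inside $O$, and to be $\Phi+\rho$ outside $O$. Then $\theta$ is smooth, and $x+\ddb\theta$ is positive on the manifold $A\setminus A'$. Since $\Phi$ is bounded, $\theta=\psi'$ near $A'$. So $\theta-\psi'$ has compact support in $A\setminus A'$, and we can extend $\theta$ to a smooth function on $X$ equal to $\psi'$ near $A'$.

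It remains to deal with the normal directions. Let $g:=\sum_a\chi_a\sum_b|f_{ab}|^2$, where $(\chi_a)$ is a finite smooth partition of unity on $X$ and the $f_{ab}$ generate the reduced ideal of $A$ near the support of $\chi_a$. At every point of $A$ we have $\ddb g\ge0$. At $z\in A\setminus A'$, the kernel of $q_{\ddb g}$ is $T_zA\oplus T_zA$, and $q_{x+\ddb\theta}$ is positive definite on this kernel. At $z\in A'$, the form $x+\ddb\theta$ is already positive. Hence at each $z\in A$, the form $x+\ddb(\theta+Cg)$ is positive on $T_zX$ for $C$ large. The subset of $A$ where this holds is open and increases with $C$, so by compactness one $C$ works on all of $A$. We take $\psi=\theta+Cg$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-num}]
By Lemma~\ref{lem-cone}(i), $\hK(X)$ is a non-empty connected open subset of $\cP(X)$. By Proposition~\ref{pro-ind} with $A=X$, it is also closed in $\cP(X)$.
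\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-norm}]
Let $\xi_t:=\alpha+t\sigma-t\bar\sigma$, and let $b$ be the infimum in the statement. By definition, for $t\ge0$ we have $\xi_t\in\hK(X)$ if and only if $tb<1$. Since $\sigma\ne0$, Lemma~\ref{lem-cone}(ii) shows that $b>0$. All the integrals $\int_Z\xi_t^{\dim Z}$ are positive for $0\le t<1/b$, hence non-negative for $t=1/b$. The class $\xi_{1/b}$ is nef and does not lie in $\hK(X)$. By Theorem~\ref{thm-num} it does not lie in $\cP(X)$, so one of these integrals vanishes at $t=1/b$.
\end{proof}

\section{The twisted Hodge group and algebraicity}\label{sec-alg}

We keep the notation of Section~\ref{ssec-Hdg}.

\begin{proof}[Proof of Theorem~\ref{thm-Hdg}]
Let $Z\subset X$ be a subvariety of dimension $k$. The polynomial $\xi\mapsto\int_Z\xi^k$ on $H^2(X,\bC)$ is defined over $\bQ$. It is $h$-invariant, because only the $(k,k)$-part of $\xi^k$ contributes. Hence it is $G(\bC)$-invariant. It follows that $G^\dagger$ preserves $\cP(X)$. Being connected, $G^\dagger$ preserves each connected component of $\cP(X)$, and $\hK(X)$ is one of them by Theorem~\ref{thm-num}. The last assertion follows from Lemma~\ref{lem-cone}(i).
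\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cycles}]
Write $Z=\sum_jm_jZ_j$ with $m_j>0$. Let $\iota_j\colon Y_j\to X$ be a resolution of $Z_j$ followed by the inclusion.

Assume (i). Each $Y_j$ is K\"ahler and Moishezon, hence projective. Since $[Z]\cdot\xi=\sum_jm_j\iota_{j*}\iota_j^*\xi$, the Hodge structure $[Z]\cdot H^2(X,\bQ)$ is, up to a Tate twist, a subquotient of $\bigoplus_jH^2(Y_j,\bQ)$. So it is polarizable, which is (ii).

Assume (ii). Then the quotient $V$ of $H^2(X,\bQ)$ by the kernel of the cup product with $[Z]$ is polarizable. By Lemma~\ref{lem-pol}, the $G^\dagger$-orbit of the image of $\alpha$ in $V_\bC$ is bounded. The linear form $\xi\mapsto\int_Z\alpha^{k-1}\cdot\xi$ factors through $V_\bC$, which gives (iii).

Assume (iii). By Theorem~\ref{thm-Hdg}, each of the numbers
$$\int_{Z_j}\alpha^{k-1}\cdot g\alpha=\int_{Z_j}\alpha^{k-1}\cdot(g\alpha)^{1,1}$$
is positive. So each of them is bounded as $g$ ranges over $G^\dagger$. Fix $j$, write $\iota\colon Y\to X$ for $\iota_j$, and put $\beta:=\iota^*\alpha$. The group $G$ acts on the quotient Hodge structure $V:=\iota^*H^2(X,\bQ)\subset H^2(Y,\bQ)$. For $g\in G^\dagger$, the class $g\beta=\iota^*(g\alpha)\in W(Y)$ is nef, by Theorem~\ref{thm-Hdg} and Lemma~\ref{lem-cone}(iii).

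We first show that the orbit $G^\dagger\beta$ is bounded. The class $\beta$ is nef and $\beta^k>0$. By Proposition~\ref{pro-current}, there is a K\"ahler class $\kappa$ on $Y$ such that $\beta-\kappa$ contains a closed positive current. The product of $\beta-\kappa$ with any $k-1$ nef classes of type $(1,1)$ is non-negative. Replacing the factors $\kappa$ by $\beta$ one at a time, we get
$$\int_Y\kappa^{k-1}\cdot(g\beta)^{1,1}\le\int_Y\beta^{k-1}\cdot(g\beta)^{1,1}=\int_{Z_j}\alpha^{k-1}\cdot g\alpha\le C .$$
The orbit is therefore bounded, by Lemma~\ref{lem-cone}(ii).

Let $\Omega\subset V_\bC\cap W(Y)$ be the closed convex hull of this orbit. It is compact and $G^\dagger$-invariant, and it consists of nef classes. Let $b$ be its barycenter for the Lebesgue measure on its affine span. Then $b$ is fixed by $G^\dagger$, hence by its Zariski closure $G(\bC)$. In particular $b$ has type $(1,1)$. As $b\in W(Y)$, it is real, so $b\in V^G\otimes\bR$.

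The barycenter lies in the relative interior of $\Omega$, so $b=t\beta+(1-t)b'$ for some $t\in(0,1]$ and $b'\in\Omega$. Taking $(1,1)$-parts, we see that $b-t\kappa$ contains a closed positive current. Hence every class of $H^{1,1}(Y,\bR)$ close to $b$ contains a K\"ahler current. Since $V^G$ is dense in $V^G\otimes\bR$, some integral class on $Y$ contains a K\"ahler current. A compact complex manifold with this property is Moishezon \cite{JS93}. So $Y$ and $Z_j$ are Moishezon, which proves (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-hom}]
Cycles of dimension zero are Moishezon, so we only consider cycles of positive dimension. If $[Z]=f_*c$, then $[Z]\cdot\xi=f_*(c\cdot f^*\xi)$ for all $\xi\in H^2(X,\bQ)$. So $[Z]\cdot H^2(X,\bQ)$ is a sub-Hodge structure of the image of the Gysin morphism of $f$. That image is polarizable, and Theorem~\ref{thm-cycles} shows that $Z$ is Moishezon. For the second sentence of (i), we take for $Y$ the disjoint union of resolutions of the given Moishezon subvarieties. For (ii), the fundamental cycles of the fibers of a proper flat morphism over a connected base are homologous to one another, so (i) applies.
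\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-OP}]
If $X$ is projective, then $H^2(X,\bQ)$ is polarizable. By Lemma~\ref{lem-pol}, $G^\dagger$ is then a closed subgroup of a unitary group, hence compact. Conversely, if $G^\dagger$ is compact, then condition (iii) of Theorem~\ref{thm-cycles} holds for $Z=X$. So $X$ is Moishezon and K\"ahler, hence projective.

Finally, let $c$ be a rational interior point of $\cK(X)^\vee$, and let $\alpha\in\cK(X)$. The linear form $\xi\mapsto\int_Xc\cdot\xi$ is rational and $h$-invariant, so it is $G$-invariant. By Theorem~\ref{thm-Hdg}, the classes $(g\alpha)^{1,1}$ with $g\in G^\dagger$ all lie in
$$\Bigl\{\alpha'\in\cK(X)\ \Big|\ \int_Xc\cdot\alpha'=\int_Xc\cdot\alpha\Bigr\}.$$
This set is bounded because $c$ is interior to the dual cone. So condition (iii) of Theorem~\ref{thm-cycles} holds for $Z=X$, and $X$ is projective.
\end{proof}

\end{document}
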